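\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{Weak $\eps$-nets and the square root of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every subset of $\{0,\ldots,M\}^d$ has a weak $\eps$-net for convex sets of size $\exp O\big(\sqrt{d\log(2dM)\log(1/\eps)}\big)$, and that this is best possible, apart from the constant, in a wide range of the parameters. So for integer coordinates of polynomial size the exponent of $1/\eps$ is of order $\sqrt d$ rather than $d$, and for fixed $\eps$ the net is subexponential in the dimension. The same bound holds for arbitrary sets in the unit ball if an error $1/M$ is allowed. We also find the order of the exponent in the no-dimension weak $\eps$-net theorem: with error $\delta$ it is $1/\delta$, while the earlier bound was $1/\delta^2$.
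\end{abstract}

\section{Introduction}

The weak $\eps$-net theorem of Alon, B\'ar\'any, F\"uredi and Kleitman~\cite{ABFK} is one of the main tools of combinatorial convexity. Given a finite set $P\subset\R^d$ and $\eps>0$, call a set {\sl heavy} if it contains at least $\eps|P|$ points of $P$. A {\sl weak $\eps$-net} for $P$ is a set $F\subset\R^d$ that meets every heavy convex set. The theorem says that there is such an $F$ whose size is bounded in terms of $d$ and $\eps$ alone.

What is the role of the dimension here? In the published upper bounds the exponent of $1/\eps$ is about $d$, so they are exponential in $d$ even when $\eps=1/2$. In the best lower bounds it is of order $\sqrt d$. Our main result shows that the square root is the truth for integer points of polynomial size. Throughout, logarithms are natural, $c$ denotes positive absolute constants, and the constants in $O(\cdot)$ are absolute unless a subscript says otherwise.

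\begin{theorem}\label{th:main}
Let $d,M\ge1$ be integers and $0<\eps\le 1/2$. Every $P\subset\{0,\ldots,M\}^d$ has a weak $\eps$-net $F$ with
\[
\log|F|=O\left(\sqrt{d\,\log(2dM)\,\log(1/\eps)}\right).
\]
If $M\ge\max\{d,16\}$ and $M^{-d}\le\eps\le M^{-3}$, then for some $P\subset\{0,\ldots,M\}^d$ every weak $\eps$-net $F$ satisfies
\[
\log|F|\ge c\sqrt{d\,\log M\,\log(1/\eps)}.
\]
\end{theorem}

Note that $P$ is a weak $\eps$-net for itself, and that about $1/\eps$ points can be forced by disjoint heavy sets. The logarithm of the right answer is, up to a constant factor, the geometric mean of the logarithms of these two trivial bounds.

What happens when the coordinates are arbitrary real numbers? Then the same estimate holds, provided that the net is only required to come very close to the heavy convex sets.

\begin{theorem}\label{th:approx}
Let $P$ be a finite set in the unit ball of $\R^d$, $0<\eps\le1/2$ and $0<\rho\le1$. There is a set $F$ such that $\dist(F,C)\le\rho$ for every heavy convex set $C$, and
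\[
\log|F|=O\left(\sqrt{d\,\log(2d/\rho)\,\log(1/\eps)}\right).
\]
\end{theorem}

For fixed $\eps$ this is subexponential in $d$ even when $\rho=\exp(-d^{0.99})$. At the other end of the scale, when the error is a fixed number $\delta$, the dimension drops out completely. This was discovered by Adiprasito, B\'ar\'any, Mustafa and Terpai~\cite{ABMT}, whose no-dimension weak $\eps$-net theorem has an exponent of order $1/\delta^2$. Here, too, the right exponent is the square root of the known one.

\begin{theorem}\label{th:nodim}
Let $P$ be a finite set in the unit ball of $\R^d$, $0<\eps\le1/2$ and $0<\delta\le1$. There is a set $F$ such that $\dist(F,C)\le\delta$ for every heavy convex set $C$, and
\[
|F|=O\left(\delta^{-4}\eps^{-2-12/\delta}\right).
\]
If $\eps\le1/8$ and $\delta\le1/128$, then for a suitable $d$ and $P$ every such $F$ has at least $\frac12\eps^{-c/\delta}$ points.
\end{theorem}

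One case is left open: arbitrary real coordinates with no error at all. We do not improve the general upper bound there. Theorem~\ref{th:main} shows, however, that an integer example with exponent linear in $d$, if there is one, needs coordinates as large as $\eps^{-\Omega(d)}$.

\section{Weak $\eps$-nets on the grid}\label{sec:grid}

All upper bounds will be proved for weighted sets. So $\mu$ is a probability measure with finite support $P$, and a set is heavy if its measure is at least $\eps$. The upper bound in Theorem~\ref{th:main} has the following more precise form.

\begin{theorem}\label{th:precise}
Assume $P\subset\{0,\ldots,M\}^d$ and $0<\eps\le1/2$. Set $L=\log\big((d+1)^2M+1\big)$ and $\ell=\log(1/\eps)$. Then $\mu$ has a weak $\eps$-net $F\subset(d+1)^{-2}\Z^d$ with
\[
|F|=O\left(d^5L^3\ell\,\eps^{-2}\exp\big(2\sqrt{dL\ell}\big)\right).
\]
\end{theorem}

For instance, when $d$ and $A$ are fixed and $M\le\eps^{-A}$, the size of the net is
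\begin{equation}\label{eq:fixed}
O_{d,A}\left(\eps^{-2\sqrt{Ad}-2}\log^4(1/\eps)\right).
\end{equation}

The proof rests on a result in which integrality plays no role. For $K\subset P$ and $q\in\R^d$ define the {\sl depth} of $q$ in $K$ as
\[
\dep(K,q)=\min\{\mu(K\cap H): H \mbox{ is a closed halfspace containing } q\}.
\]
It can only increase when $K$ is enlarged. Suppose that a finite set $Q$, possibly a huge one, contains a deep point of every subset of $P$. Then a very small part of $Q$ is already a weak $\eps$-net.

\begin{theorem}\label{th:thin}
Let $P\subset\R^d$, $|P|=n\ge2$, and $0<\kappa\le1$. Assume that $Q\subset\R^d$ is finite and that for every $K\subset P$ there is $q\in Q$ with $\dep(K,q)\ge\kappa\mu(K)$. Let $0<\eps\le1/2$, let $J\ge1$ be an integer, and set $\tau=\kappa\eps^J/2$. Then $\mu$ has a weak $\eps$-net $F\subset Q$ with
\[
|F|=O\left(\frac{d\log n\,\log(1/\tau)}{\eps\,\tau}\cdot|Q|^{1/J}\right).
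\]
\end{theorem}

The square root comes from balancing $\eps^{-J}$ against $|Q|^{1/J}$. The lower bound in Theorem~\ref{th:main} follows from the next statement, where no weak net can be much smaller than $P$ itself.

\begin{theorem}\label{th:lower}
Let $j,r,N$ be positive integers and $\eps=\frac12(jN^2)^{-r}$. There is a set $P\subset\{1,\ldots,N^2\}^{rj(j+3)/2}$ of $N^{jr}$ points such that every weak $\eps$-net for $P$ has at least $|P|/2$ points.
\end{theorem}

The case $r=1$ and (\ref{eq:fixed}) show that for $M\le1/\eps$ and fixed $d$ the best exponent lies between $\sqrt{d/2}-O(1)$ and $2\sqrt d+2$. For constant $\eps$, Theorem~\ref{th:main} is tight up to a factor $\sqrt{\log d}$ in the exponent, already for the vertices of the cube.

\begin{corollary}\label{cor:cube}
Let $2^{-d/2}\le\eps\le1/8$. Every $P\subset\{0,1\}^d$ has a weak $\eps$-net of size $\exp O\big(\sqrt{d\log d\log(1/\eps)}\big)$, and some $P\subset\{0,1\}^d$ has none of size less than $\frac12\exp\big(c\sqrt{d\log(1/\eps)}\big)$.
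\end{corollary}

\section{Earlier and related results}

Weak $\eps$-nets are an ingredient of the $(p,q)$-theorem of Alon and Kleitman~\cite{AK}, and Alon, Kalai, Matou\v{s}ek and Meshulam~\cite{AKMM} singled out their size as one of the important open problems of combinatorial geometry. The exponent in~\cite{ABFK} is slightly below $d+1$. Chazelle et al.~\cite{CEG} lowered it to $d$, up to logarithmic factors; see also Matou\v{s}ek and Wagner~\cite{MW}. Rubin~\cite{Ru2,Ru} reached $3/2+o(1)$ in the plane, $2.558+o(1)$ in $\R^3$, and a value just below $d-1/2$ for $d\ge4$. These bounds hold for all real point sets.

On the other side, Matou\v{s}ek~\cite{MatL} showed in 2002 that a weak $\frac1{50}$-net may need $ce^{\sqrt{d/2}}$ points. In fixed dimension the record was for a long time $\Omega_d(\eps^{-1}\log^{d-1}(1/\eps))$, due to Bukh, Matou\v{s}ek and Nivasch~\cite{BMN}. Very recently Bhore, Browne and Zheng~\cite{BBZ} proved the first polynomially superlinear lower bounds, with exponent $3/2$ in $\R^3$ and $\sqrt{d/2}+O(1)$ in $\R^d$, by applying a quadratic lift to grid configurations with many incidences. Theorem~\ref{th:lower} uses such a lift, together with the grid of points and hyperplanes familiar from~\cite{AS}. Its case $r=1$ gives their exponent and is not claimed as new. We only add a product step, which covers the whole range in Theorem~\ref{th:main}. Similarly, the lower bound in Corollary~\ref{cor:cube} is, for constant $\eps$, a discrete version of Matou\v{s}ek's. The upper bounds are the main contribution of this paper.

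The no-dimension theorem of~\cite{ABMT} gives $r^r\eps^{-r}$ points that come within $3.5D/\sqrt r$ of every heavy convex set, where $D$ is the diameter of $P$. Ivanov~\cite{Iv} extended it to Banach spaces of non-trivial type. For the smaller distance $D/\sqrt r$, Theorem~\ref{th:nodim} needs $O(r^2\eps^{-2-12\sqrt r})$ points.

Several ideas in the proofs are borrowed. Passing to a fractional transversal by duality goes back to~\cite{AK}, and intersecting a few random sets is the device of dependent random choice~\cite{FS}. The peeling in Lemma~\ref{l:grid} is in the spirit of the outlier removal of Dunagan and Vempala~\cite{DV}. That hypercontractivity bounds correlation, which we use in Lemma~\ref{l:weights}, is due to Ahlswede and G\'acs~\cite{AG}. Reweighting arguments with a square root saving appear in Lovett's work on the log-rank conjecture~\cite{Lo} and in that of Barak, Kothari and Steurer~\cite{BKS}. Finally, the example in the next section is modelled on the lower bound of Babai, Frankl and Simon~\cite{BFS} for set disjointness.

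\section{Weak $\eps$-nets without dimension}

Rounding to a grid is of no use when $d$ is unbounded, so Theorem~\ref{th:nodim} needs a different argument. Its point is that, given a random heavy set $K$, one can reweight $P$ and the distribution of $K$, at a cost of $\eps^{O(1/\delta)}$, so that the centroid of $K$ is typically within $\delta$ of the centroid of $P$.

The order $1/\delta$ cannot be improved, as the vertex set of a product of simplices shows.

\begin{theorem}\label{th:simplices}
Let $h\ge2$ and $b\ge1$ be integers and $\eps=\frac12(1-\frac1h)^b$. There is a set $P\subset\{0,b^{-1/2}\}^{bh}$ of unit vectors with the following property. If $\dist(F,C)\le\frac1{64h}$ for every heavy convex set $C$, then $|F|\ge\frac12e^{b/6}$.
\end{theorem}

\section{Applications}\label{sec:appl}

We give two applications. The first is that a slight random perturbation of the points makes the error in Theorem~\ref{th:approx} unnecessary.

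\begin{theorem}\label{th:smooth}
Let $X$ be any random point of $[0,1]^d$, let $Y$ be independent of $X$ and uniform on $[0,\sigma]^d$ where $0<\sigma\le1$, and let $0<\eps\le1/2$. There is a set $F$ that meets every convex set $C$ with $\Pr(X+Y\in C)\ge\eps$, and
\[
\log|F|=O\left(\sqrt{d\,\log\big(d/(\eps\sigma)\big)\,\log(1/\eps)}\right).
\]
\end{theorem}

The second is a quantitative form of the no-dimension $(p,q)$-theorem, which is stated in~\cite{ABMT} with distance $7/\sqrt k$ and an unspecified number of points. Write $B$ for the unit ball of $\R^d$.

\begin{theorem}\label{th:pq}
Let $p\ge q\ge k\ge2$, and let $\F$ be a finite family of convex bodies in $\R^d$ such that among any $p$ of them some $q$ have a common point in $B$. Then there is a set $S$ of $p^{O(k^{3/2})}$ points with $\dist(S,K)\le2/\sqrt k$ for every $K\in\F$.
\end{theorem}

The proofs come in the following order. Section~\ref{sec:thin} proves Theorem~\ref{th:thin}, and Section~\ref{sec:upper} derives the upper bounds on the grid from it. Section~\ref{sec:lower} contains the matching construction. Sections~\ref{sec:nodim} and~\ref{sec:simplices} deal with the two halves of Theorem~\ref{th:nodim}, and the last section with the applications.

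\section{Proof of Theorem~\ref{th:thin}}\label{sec:thin}

In this section a heavy set is a subset $K\subset P$ with $\mu(K)\ge\eps$. We have to meet the convex hull of each of them. Set
\[
\theta=\eps\,(2|Q|)^{-1/J}\quad\mbox{and}\quad D(K)=\{q\in Q:\dep(K,q)\ge\tau\}.
\]

\begin{lemma}\label{l:common}
For every random heavy set $K$ there is $q\in Q$ with $\Pr(q\in D(K))\ge\theta$.
\end{lemma}

{\bf Proof.} Take independent copies $K_1,\ldots,K_J$ of $K$ and let $A$ be their intersection. By Jensen's inequality
\[
\Ex\,\mu(A)=\sum_{p\in P}\mu(p)\Pr(p\in K)^J\ge\Big(\sum_{p\in P}\mu(p)\Pr(p\in K)\Big)^J=\big(\Ex\,\mu(K)\big)^J\ge\eps^J.
\]
As $\mu(A)\le1$, the event $\mu(A)\ge\eps^J/2$ has probability at least $\eps^J/2$. When it occurs, some $q\in Q$ has $\dep(A,q)\ge\tau$, and this $q$ lies in $D(K_i)$ for every $i$. The union bound and independence give
\[
\sum_{q\in Q}\Pr(q\in D(K))^J\ge\frac{\eps^J}2.
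\]
So one of the terms is at least $\eps^J/(2|Q|)=\theta^J$. \qed

\medskip
By the lemma and the minimax theorem for finite games, there is a probability measure $\nu$ on $Q$ with
\begin{equation}\label{eq:nu}
\nu(D(K))\ge\theta\quad\mbox{for every heavy }K.
\end{equation}

There are too many heavy sets for a union bound, and this is where depth is needed. We use the $\eps$-net theorem of Haussler and Welzl~\cite{HW}, in the form given in~\cite[Section 10.2]{MatB}. It says that for $\tau\le1/2$, the support of a finitely supported probability measure on $\R^d$ contains a set of at most $s=O\big(\frac d\tau\log\frac1\tau\big)$ points that meets every closed halfspace of measure at least $\tau$. Apply it to the normalized restriction of $\mu$ to a heavy set $K$. We get a non-empty $S(K)\subset K$ with $|S(K)|\le s$ that meets every closed halfspace $H$ with $\mu(K\cap H)\ge\tau$.

If $q\notin\conv S(K)$, then some closed halfspace contains $q$ and misses $S(K)$, so $\dep(K,q)<\tau$. Thus
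\[
D(K)\subset\conv S(K)\subset\conv K,
\]
and $\nu(\conv S(K))\ge\theta$ by (\ref{eq:nu}).

There are at most $n^s$ distinct sets $S(K)$. Let $F$ consist of $m=\lfloor s\log n/\theta\rfloor+1$ independent points with distribution $\nu$. The probability that $F$ misses one of the sets $\conv S(K)$ is at most $n^se^{-\theta m}<1$. So some choice of $F$ is a weak $\eps$-net, and $m$ satisfies the required bound. \qed

\section{Proof of Theorems~\ref{th:precise} and~\ref{th:approx}}\label{sec:upper}

We apply Theorem~\ref{th:thin} with
\[
Q=(d+1)^{-2}\Z^d\cap[0,M]^d,\qquad\mbox{so that}\qquad|Q|=e^{dL}.
\]
The centre point theorem gives a deep point of every $K\subset P$, but it gives no control on the denominators. The next lemma provides a slightly less deep point in $Q$.

\begin{lemma}\label{l:grid}
Let $P\subset\{0,\ldots,M\}^d$ and $\kappa=1/(10d^2L)$. For every $K\subset P$ there is $q\in Q$ with $\dep(K,q)\ge\kappa\mu(K)$.
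\end{lemma}

{\bf Proof.} First we attach a point $q(A)\in Q$ to every non-empty $A\subset P$. Let $C=\conv A$, let $k=\dim C$, and let $z$ be the centre of gravity of $C$ with respect to $k$-dimensional volume. By Carath\'eodory's theorem $z=\sum_{i=0}^d\alpha_ip_i$ is a convex combination of points $p_i\in A$. Since $\sum_i\lceil d(d+1)\alpha_i\rceil\le(d+1)^2$, there are integers $n_i\ge d(d+1)\alpha_i$ with sum $(d+1)^2$. Define
\[
q(A)=\frac1{(d+1)^2}\sum_{i=0}^dn_ip_i=\frac d{d+1}z+\frac1{d+1}x,\qquad\mbox{where}\quad x=\sum_{i=0}^d\frac{n_i-d(d+1)\alpha_i}{d+1}\,p_i.
\]
Then $q(A)\in Q$ and $x\in C$.

Suppose $k\ge1$. The point $q(A)$ is the centre of gravity of $C'=\frac d{d+1}C+\frac1{d+1}x\subset C$, and $\vol_kC'=(\frac d{d+1})^k\vol_kC\ge e^{-1}\vol_kC$. By Gr\"unbaum's theorem~\cite{Gr}, a closed halfspace containing the centre of gravity of a convex body contains at least $1/e$ of its volume. So every closed halfspace $H$ containing $q(A)$ satisfies $\vol_k(C\cap H)\ge e^{-2}\vol_kC$. As $\conv(A\setminus H)\subset C\setminus H$, we have
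\begin{equation}\label{eq:peel}
\vol_k\conv(A\setminus H)\le(1-e^{-2})\vol_k\conv A\le e^{-1/8}\vol_k\conv A.
\end{equation}

Now assume that the lemma fails for $K$; then $K\ne\emptyset$. Start with $A=K$. While $A$ is non-empty, choose a closed halfspace $H$ containing $q(A)$ with $\mu(K\cap H)<\kappa\mu(K)$, and replace $A$ by $A\setminus H$. Each step removes a point because $q(A)\in\conv A$, so the process ends with the empty set.

We count the steps. The dimension of $\conv A$ never increases, and at most one step is made in dimension $0$. In dimension $k\ge1$ the volume of $\conv A$ is at most $(M\sqrt d)^k$. It is at least $1/k!$, because $\conv A$ contains a $k$-simplex with integer vertices, and the Gram determinant of its edges at a vertex is a positive integer. By (\ref{eq:peel}), the number of steps made in dimension $k$ is therefore at most
\[
1+8\log\big(k!(M\sqrt d)^k\big)\le1+8kL.
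\]
In total there are at most $(d+1)+4d(d+1)L\le10d^2L=1/\kappa$ steps. Each removes less than $\kappa\mu(K)$ of the measure, yet together they remove all of $K$. This is a contradiction. \qed

\medskip
{\bf Proof} of Theorem~\ref{th:precise}. We may assume $|P|\ge2$. Use Theorem~\ref{th:thin} with $Q$ and $\kappa$ as above and with $J=\lceil\sqrt{dL/\ell}\,\rceil$. Then $\log n\le dL$, and
\[
|Q|^{1/J}\le\exp\sqrt{dL\ell},\qquad\frac1\tau\le20d^2L\,\eps^{-1}\exp\sqrt{dL\ell},\qquad\log\frac1\tau=O(dL\ell).
\]
Multiplying these gives the statement. \qed

\medskip
The upper bound in Theorem~\ref{th:main} follows, since $L=O(\log(2dM))$. Indeed, if $\ell\le dL$, then $\eps^{-2}\le\exp(2\sqrt{dL\ell})$, and $d^5L^3\ell$ is bounded by a polynomial in $dL\ell$. If $\ell>dL$, take $F=P$, for which $\log|F|\le dL\le\sqrt{dL\ell}$.

\medskip
{\bf Proof} of Theorem~\ref{th:approx}. Let $M=\lceil\sqrt d/\rho\rceil$ and move every point of $P$, with its weight, to a nearest point of the grid of mesh $2/M$ in $[-1,1]^d$. No point moves by more than $\sqrt d/M\le\rho$. Let $F$ be the weak $\eps$-net for the new measure given by Theorem~\ref{th:main}. If $C$ is a heavy convex set, then $C+\rho B$ is convex and heavy for the new measure, so it meets $F$. \qed

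\section{Proof of Theorem~\ref{th:lower}}\label{sec:lower}

Write $[N]=\{1,\ldots,N\}$. For $x\in[N]^j$ let $\phi(x)$ be the vector of all monomials of degree $1$ and $2$ in the coordinates of $x$; it has $j(j+3)/2$ entries. Let $P$ consist of the points $(\phi(x^1),\ldots,\phi(x^r))$ with $x^1,\ldots,x^r\in[N]^j$. We identify such a point with $(x^1,\ldots,x^r)$.

A {\sl label} is a sequence $t=(a^1,b^1,\ldots,a^r,b^r)$ with $a^i\in[N]^j$ and $b^i\in[jN^2]$. It defines
\[
K_t=\{(x^1,\ldots,x^r)\in P:\langle a^i,x^i\rangle=b^i\mbox{ for every }i\}.
\]
There are $N^{jr}(jN^2)^r$ labels. Each point of $P$ lies in $K_t$ for exactly $N^{jr}$ of them, so $\sum_t|K_t|=N^{2jr}$. The expression $g_t=\sum_i(\langle a^i,x^i\rangle-b^i)^2$ is an affine function of the coordinates of $P$. It is non-negative on $P$ and its zero set in $P$ is $K_t$.

Let $F$ be a weak $\eps$-net; we may assume $F\subset\conv P$. For $q\in F$ let $V(q)$ be the set of those points of $P$ that occur with positive coefficient in some convex combination equal to $q$. Let $K'_t$ be obtained from $K_t$ by deleting $V(q)$ for every $q\in F$ with $V(q)\subset K_t$.

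We claim that $F$ misses $\conv K'_t$. If $q\in F\cap\conv K'_t$, then $g_t(q)=0$, so $g_t$ vanishes on $V(q)$. Thus $V(q)\subset K_t$, and $V(q)$ was deleted. But a convex combination of points of $K_t'$ that equals $q$ uses points of $V(q)$, a contradiction. Hence $|K'_t|<\eps|P|$ for every $t$, and
\begin{equation}\label{eq:left}
\sum_t|K'_t|\le N^{jr}(jN^2)^r\cdot\eps N^{jr}=\tfrac12N^{2jr}.
\end{equation}

Next we count the deletions caused by a single $q$. Let $E_i\subset\R^j$ be the affine hull of the $i$th components of the points of $V(q)$, and let $k_i=\dim E_i$. A $k$-dimensional flat projects injectively to some $k$ coordinates, so it contains at most $N^k$ points of $[N]^j$. Therefore $|V(q)|\le\prod_iN^{k_i}$. If $V(q)\subset K_t$, then $a^i$ is orthogonal to $E_i$, which leaves at most $N^{j-k_i}$ choices for it, and $a^i$ determines $b^i$. So $q$ causes at most $\prod_iN^{k_i}N^{j-k_i}=N^{jr}$ deletions in all the sets $K_t$ together. By (\ref{eq:left}) at least $\frac12N^{2jr}$ deletions were made, so $|F|\ge\frac12N^{jr}$. \qed

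\medskip
To get the lower bound in Theorem~\ref{th:main}, write $\ell=\log(1/\eps)$ and set
\[
N=\lfloor\sqrt M\rfloor,\qquad r=\left\lfloor\frac\ell{3\log M}\right\rfloor,\qquad j=\left\lfloor\sqrt{\frac d{2r}}\right\rfloor.
\]
The assumptions give $1\le r\le d/3$ and $1\le j\le M$. The dimension $rj(j+3)/2$ is at most $2rj^2\le d$, and $\frac12(jN^2)^{-r}\ge M^{-3r}\ge\eps$. So every weak $\eps$-net for $P$ has at least $\frac12N^{jr}\ge N^{jr/2}$ points, as $N\ge4$. It remains to note that $\log N\ge\frac13\log M$ and $jr\ge\frac12\sqrt{dr/2}\ge\frac12\sqrt{d\ell/(12\log M)}$.

\section{Proof of the upper bound in Theorem~\ref{th:nodim}}\label{sec:nodim}

Again heavy sets are subsets of $P$. Call $\xi=(v,q)$ a {\sl test} if $v:P\to[0,1]$ and $q\in\conv P$. For a test $\xi$ and $K\subset P$ define
\begin{align*}
\Phi_\xi(x,y)&=v(x)v(y)\big(\delta^2-\langle x-q,y-q\rangle\big),\\
G_\xi(K)&=\sum_{x,y\in K}\mu(x)\mu(y)\Phi_\xi(x,y).
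\end{align*}
Put $m=\sum_{x\in K}\mu(x)v(x)$. If $m=0$, then $G_\xi(K)=0$. Otherwise
\begin{equation}\label{eq:G}
G_\xi(K)=m^2\big(\delta^2-|z_K-q|^2\big),\qquad\mbox{where}\quad z_K=\frac1m\sum_{x\in K}\mu(x)v(x)x\in\conv K.
\end{equation}
So $G_\xi(K)>0$ implies $\dist(q,\conv K)<\delta$. Write $G^+_\xi=\max\{G_\xi,0\}$, and set $\alpha=2/\delta$ and $\theta=\frac14\delta^2\eps^{3\alpha+1}$.

\begin{lemma}\label{l:weights}
For every probability distribution $\lambda$ on the heavy sets there is a test $\xi$ with $\sum_K\lambda(K)G^+_\xi(K)\ge\theta$.
\end{lemma}

{\bf Proof.} Let $\gamma=1+1/\alpha$. Consider non-negative functions $u$ on the support of $\lambda$ and $w$ on $P$, of norm one in $L^\gamma(\lambda)$ and $L^\gamma(\mu)$ respectively. Choose them to maximize
\[
\Lambda(u,w)=\sum_K\sum_{p\in K}\lambda(K)\mu(p)u(K)w(p),
\]
and let $R$ be the maximum. The constant functions show that $R\ge\eps$. By the equality case of H\"older's inequality,
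\begin{equation}\label{eq:first}
\sum_{p\in K}\mu(p)w(p)=R\,u(K)^{1/\alpha}\qquad\mbox{and}\qquad\sum_{K\ni p}\lambda(K)u(K)=R\,w(p)^{1/\alpha}.
\end{equation}
The left hand sides are at most $1$, so $u,w\le\eps^{-\alpha}$.

Let $(K,p)$ be the random pair, with $p\in K$, that has distribution $\lambda(K)\mu(p)u(K)w(p)/R$. By (\ref{eq:first}) its marginals are $\lambda u^\gamma$ and $\mu w^\gamma$. Suppose $a=a(K)$ and $b=b(p)$ have mean zero. For small $t$,
\[
\Lambda\big(u(1+ta),w(1+tb)\big)=R\,(1+t^2\,\Ex\,ab),\qquad\|u(1+ta)\|_\gamma=1+\frac{t^2}{2\alpha}\Ex\,a^2+o(t^2),
\]
and similarly for $w(1+tb)$. The maximality of $R$ gives $\Ex\,ab\le\frac1{2\alpha}(\Ex\,a^2+\Ex\,b^2)$. With the choice $a=\alpha\,\Ex[b\mid K]$ this becomes
\begin{equation}\label{eq:corr}
\Ex\big(\Ex[b\mid K]^2\big)\le\alpha^{-2}\,\Ex\,b^2.
\end{equation}

Define the test $\xi$ by $v=\eps^\alpha w$ and $q=\Ex\,p$. Then $\Ex[p\mid K]$ is the point $z_K$ in (\ref{eq:G}). Adding up (\ref{eq:corr}) over the coordinates of $p-q$ we get
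\[
\Ex\,|z_K-q|^2\le\alpha^{-2}\,\Ex\,|p-q|^2\le\delta^2/4.
\]
By Markov's inequality, the sets $K$ with $u(K)>0$ and $|z_K-q|^2\le\delta^2/2$ have total weight at least $1/2$ under $\lambda u^\gamma$. For such a set, (\ref{eq:G}) and (\ref{eq:first}) give
\[
G_\xi(K)\ge\frac{\delta^2}2\,\eps^{2\alpha}R^2u(K)^{2/\alpha}\ge\frac{\delta^2}2\,\eps^{3\alpha+1}u(K)^\gamma.
\]
The last step uses $R\ge\eps$ and $u(K)^{1/\alpha-1}\ge\eps^{\alpha-1}$, which holds because $u\le\eps^{-\alpha}$ and $\alpha\ge1$. Multiply by $\lambda(K)$ and sum over these sets. \qed

\medskip
There are finitely many heavy sets, the tests form a compact set, and $G^+_\xi(K)$ is continuous in $\xi$. So by the minimax theorem there is a random test $\xi$ with $\Ex\,G^+_\xi(K)\ge\theta$ for every heavy $K$. Take independent copies $\xi_1,\ldots,\xi_N$ of it, and independent random signs $\sigma_1,\ldots,\sigma_N$.

Symmetrization, followed by the contraction principle for the $1$-Lipschitz function $t\mapsto\max\{t,0\}$ (Lemma 6.3 and Theorem 4.12 in~\cite{LT}), gives
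\[
\Ex\max_K\Big|\frac1N\sum_{i=1}^NG^+_{\xi_i}(K)-\Ex\,G^+_\xi(K)\Big|\le\frac4N\,\Ex\max_K\Big|\sum_{i=1}^N\sigma_iG_{\xi_i}(K)\Big|.
\]
Now $G_\xi(K)$ is the scalar product in $L^2(\mu\times\mu)$ of $\Phi_\xi$ and the indicator function of $K\times K$. The indicator has norm at most $1$, and $|\Phi_\xi|\le5$ everywhere. So the right hand side is at most
\[
\frac4N\,\Ex\Big\|\sum_{i=1}^N\sigma_i\Phi_{\xi_i}\Big\|\le\frac{20}{\sqrt N},
\]
which is less than $\theta$ for $N=\lfloor400/\theta^2\rfloor+1$. Consequently there are tests $\xi_1,\ldots,\xi_N$ such that every heavy $K$ has $G_{\xi_i}(K)>0$ for some $i$. Let $F$ consist of the points $q$ of these tests. It comes within $\delta$ of $\conv K$ for every heavy $K$, and $|F|\le N=O(\delta^{-4}\eps^{-6\alpha-2})$, as required. \qed

\section{Proof of Theorem~\ref{th:simplices}}\label{sec:simplices}

Identify $x\in[h]^b$ with the unit vector $b^{-1/2}(e_{x_1},\ldots,e_{x_b})\in\R^{bh}$, where $e_1,\ldots,e_h$ is the standard basis of $\R^h$, and let $P$ be the set of these vectors. A point $z\in\conv P$ has the form $b^{-1/2}(z_1,\ldots,z_b)$ where each $z_i$ is a probability distribution on $[h]$. For $k\in[h]^b$ set
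\[
K_k=\{x\in P:x_i\ne k_i\mbox{ for every }i\},\qquad\mbox{so that}\qquad|K_k|=2\eps|P|.
\]

Let $F$ be as in the theorem. Replacing its points by their nearest points in $\conv P$, we may assume $F\subset\conv P$. For $q\in F$ let $S_i(q)=\{s\in[h]:q_i(s)\ge\frac1{20h}\}$, and observe that $q_i(S_i(q))\ge\frac{19}{20}$. We say that $k$ {\sl avoids} $q$ if $k_i\in S_i(q)$ for at most $b/10$ indices $i$, and that $x$ {\sl follows} $q$ if $x_i\in S_i(q)$ for at least $9b/10$ indices $i$.

Let $K'_k$ be obtained from $K_k$ by deleting every $x$ that follows some $q\in F$ avoided by $k$. We claim that $|q-z|>\frac1{64h}$ for all $q\in F$ and $z\in\conv K'_k$.

{\bf Case 1:} $k$ does not avoid $q$. Since $z_i(k_i)=0$ for every $i$,
\[
|q-z|^2\ge\frac1b\sum_iq_i(k_i)^2>\frac1{10}\cdot\frac1{(20h)^2}>\frac1{(64h)^2}.
\]

{\bf Case 2:} $k$ avoids $q$. Then no point of $K'_k$ follows $q$, so $\sum_iz_i(S_i(q))<9b/10$. By the Cauchy--Schwarz inequality
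\[
\frac b{20}<\sum_i\big(q_i(S_i(q))-z_i(S_i(q))\big)\le\sqrt{bh}\cdot\sqrt b\,|q-z|,
\]
and so $|q-z|>\frac1{20\sqrt h}>\frac1{64h}$.

This proves the claim. It follows that $\conv K'_k$ is not heavy, so at least half of every $K_k$ was deleted.

Choose $(k,x)$ uniformly at random among the pairs with $x\in K_k$. With probability at least $1/2$ there is $q\in F$ that is avoided by $k$ and followed by $x$. For a fixed $q$ this requires that $k_i\notin S_i(q)$ and $x_i\in S_i(q)$ for at least $8b/10$ indices $i$. These $b$ events are independent, and the $i$th has probability
\[
\frac{|S_i(q)|\,(h-|S_i(q)|)}{h(h-1)}\le\frac12.
\]
By Hoeffding's inequality, at least $8b/10$ of them occur with probability at most $e^{-0.18b}\le e^{-b/6}$. Hence $|F|\ge\frac12e^{b/6}$. \qed

\medskip
Now let $\eps\le1/8$ be given and put $r=\lfloor\log_4\frac1{2\eps}\rfloor$, so that $r\ge\frac15\log(1/\eps)$. With $b=hr$ we have $\frac12(1-\frac1h)^b\ge\frac124^{-r}\ge\eps$, so the theorem gives the lower bound $\frac12e^{hr/6}$ for this $\eps$.

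The choice $h=\lfloor1/(64\delta)\rfloor$ proves the lower bound in Theorem~\ref{th:nodim}. For Corollary~\ref{cor:cube} take $h=\lfloor\sqrt{d/r}\rfloor$. Here $h\ge2$ since $r\le d/4$, the set $\sqrt b\,P$ lies in a cube of dimension $rh^2\le d$, and $hr\ge\frac12\sqrt{dr}$. The upper bound in the corollary is the case $M=1$ of Theorem~\ref{th:main}.

\section{Proofs of the Applications}

{\bf Proof} of Theorem~\ref{th:smooth}. Let $M=\lceil8d/(\eps\sigma)\rceil$ and $t=2/M$. Round $X+Y$ to a nearest point $Z$ of the grid of mesh $t$ in $[0,2]^d$, and let $F$ be the weak $\eps/2$-net that Theorem~\ref{th:main} gives for the distribution of $Z$.

Let $C$ be convex with $\Pr(X+Y\in C)\ge\eps$, and set $C^-=\{x:x+[-t,t]^d\subset C\}$. We can pass from $C$ to $C^-$ in $d$ steps, the $i$th of which keeps the points $x$ for which the segment $[x-te_i,x+te_i]$ lies in the current convex set. This step removes length at most $2t$ from every line parallel to $e_i$, so it removes probability at most $2t/\sigma$. Thus $\Pr(X+Y\in C^-)\ge\eps-2dt/\sigma\ge\eps/2$. Since $X+Y\in C^-$ implies $Z\in C$, the set $F$ meets $C$. \qed

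\medskip
{\bf Proof} of Theorem~\ref{th:pq}. At most $p-1$ members of $\F$ miss $B$, and we spend one point on each. Replace every other member by its intersection with $B$, and consider any rational probability distribution on these sets. Among $(p-1)(k-1)+1\le pk$ independent samples, either $k$ coincide or $p$ are distinct. In both cases some $k$ of them have a common point in $B$. So $k$ independent samples have a common point in $B$ with probability at least $\eta=(ep)^{-k}$.

We use the no-dimension colourful fractional Helly theorem~\cite{ABMT}. It says that if, for $k$ finite families of convex sets, an $\eta$ fraction of the transversals have a common point in $B$, then some point is within $1/\sqrt k$ of a $1-(1-\eta)^{1/k}$ fraction of one of the families. Apply it to $k$ copies of the multiset that represents our distribution. We obtain a point within $1/\sqrt k$ of sets of total weight at least $\beta=\eta/k$. After projecting it to $B$ we may assume that it lies in $B$.

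By the minimax theorem there is a finitely supported probability measure $\mu$ on $B$ with $\mu(K+k^{-1/2}B)\ge\beta$ for each of our sets $K$. Theorem~\ref{th:nodim} with $\eps=\beta$ and $\delta=1/\sqrt k$ now gives $O(k^2\beta^{-2-12\sqrt k})=p^{O(k^{3/2})}$ points that come within $2/\sqrt k$ of every $K$. \qed

\end{document}
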